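\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DD}{{\mathcal{D}}}
\newcommand{\ep}{\hfill$\Box$ \vskip 0.08in}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Level sets of the Riesz transform in non-integer dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on a set where its $s$-Riesz transform is constant, a positive measure in $\RR^m$ has dimension at most $s+1-\delta$, where $\delta=\delta(s,m)>0$. This extends Bourgain's theorem on harmonic measure to every order and codimension. For $s=m-1$ one can take $\delta=1/2$ in all dimensions, even for signed measures.
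\end{abstract}

\section{Introduction}

Let $\mu$ be a finite Borel measure in $\RR^m$ and let $0<s<m$. We write
\[
R^s_\eps\mu(x):=\int_{|x-y|>\eps}\frac{x-y}{|x-y|^{s+1}}\,d\mu(y),\qquad R^s\mu(x):=\lim_{\eps\to0}R^s_\eps\mu(x),
\]
the latter whenever the limit exists. A {\it level set} of $R^s\mu$ is a set of the form $\{x:R^s\mu(x)=a\}$, $a\in\RR^m$. We say that $\mu$ has {\it dimension at most $d$ on $F$} if the restriction of $|\mu|$ to $F$ is carried by a Borel set of Hausdorff dimension at most $d$.

Suppose that $\mu\geq0$ has positive and finite upper $s$-density almost everywhere. Then $s$ must be an integer if $R^s\mu$ exists a.e.\ \cite{RT}, or if the associated square function is finite a.e.\ \cite{MV}. The same is expected under the weaker condition
\begin{equation}\label{max}
\sup_{\eps>0}|R^s_\eps\mu(x)|<\infty\qquad\mu-{\rm a.e.}\ x\in\RR^m,
\end{equation}
and this was proved for $s<1$ in \cite{P} and for $s>m-1$ in \cite{ENV}; see also \cite{JNRT}. The present paper does not settle that problem in the remaining range.

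We study instead measures of dimension larger than $s$. For these the density vanishes and the Riesz transform converges absolutely, so its existence says nothing about the dimension. The meaningful hypothesis is that $R^s\mu$ is {\it constant} on a set of positive measure. It is the pointwise form of the reflectionless property, which governs the blow-up approach to \eqref{max} in \cite{JN}, \cite{JNRT}. We prove that it restricts the dimension for every $s\le m-1$.

\begin{theorem}\label{tAll}
For every $s\in(0,m-1]$ there is $\delta=\delta(s,m)>0$ such that every finite positive measure $\mu$ in $\RR^m$ has dimension at most $s+1-\delta$ on each level set of $R^s\mu$.
\end{theorem}

For the Newtonian kernel we obtain an explicit gap that does not depend on $m$. Neither positivity of the measure nor the existence of a potential is needed.

\begin{theorem}\label{tHalf}
Let $\Omega\subset\RR^m$ be open, $m\geq2$, and let $V\in L^1_{loc}(\Omega,\RR^m)$ be such that $\dv V$ and $\curl V=(\partial_iV_j-\partial_jV_i)$ are Radon measures. Fix $a\in\RR^m$, and let $F$ be the set of $x\in\Omega$ such that the mean of $V$ over $B(x,r)$ tends to $a$ as $r\to0$. Then $\dv V$ and $\curl V$ have dimension at most $m-\frac12$ on $F$.

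In particular, every finite signed measure $\mu$ in $\RR^m$ has dimension at most $m-\frac12$ on each level set of $R^{m-1}\mu$.
\end{theorem}

The model for both statements is harmonic measure, which is, up to a Kelvin transform and a positive density, the equilibrium measure $\mu$ of a compact set. The potential of $\mu$ attains its maximum at $\mu$-a.e.\ point. Hence $R^{m-1}\mu=0$ at $\mu$-a.e.\ point where the lower local dimension exceeds $m-1$. In the plane such points form a null set \cite{JW}. For $m\ge3$ they need not \cite{W}, \cite{LVV}, but Bourgain \cite{B} showed that the dimension stays away from $m$. The bounds $m-\frac23$ \cite{Gap} and $m-1+e^{-2}$ \cite{BJ} were obtained recently. For harmonic measure these are better than the bound of Theorem~\ref{tHalf}. In our setting, however, there is no domain, the potential need not be constant on $F$, and no maximum principle is available.

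For general measures, the closest results we know are the following. The absolutely continuous part of $\Delta u$ vanishes on the level sets of $\nabla u$ \cite{APR}. A reflectionless measure with $s\leq m-1$ has nowhere dense support \cite{JN}.

The bound $s+1-\delta$ cannot be replaced by $s$. For an integer $s\geq2$ this follows from the examples of \cite{W}, \cite{LVV} in $\RR^{s+1}\subset\RR^m$. For non-integer $s>1$, the Riesz transform of the measure $(1-|x|^2)^{(s-1-k)/2}dx$ on the unit ball of $\RR^k$, $k=\lceil s\rceil$, vanishes in that ball \cite{L}. Thus $\delta\leq s+1-\lceil s\rceil$. The same example shows that for $s>m-1$ the dimension can equal $m$.

Both proofs smooth the measure by the heat flow and average over scales, in the spirit of the local entropy averages of \cite{HS}. Theorem~\ref{tAll} also uses the $(s+1)$-convexity of the Riesz kernel \cite{HL}. Theorem~\ref{tHalf} uses the gradient inequality of Stein and Weiss \cite{SW} and the sum of squares \eqref{sos} below.

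\section{Preliminary estimates}

The points at which the lower local dimension of a finite measure is at most $d$ form a set of Hausdorff dimension at most $d$ (see \cite[Theorem 6.9]{Ma}). Therefore, if $\mu$ does not have dimension at most $d$ on $F$, there are $d'>d$, $C_0>0$ and a compact set $F_0\subset F$ such that
\begin{equation}\label{frost}
|\mu|(F_0)>0,\qquad |\mu|(B(x,r))\leq C_0r^{d'}\quad\mbox{for all }x\in F_0,\ r>0.
\end{equation}
The exponent $d'$ may be lowered at will. Below, $C$ and $c$ denote positive constants depending only on $s$ and $m$, and $C_\mu$, $c_\mu$ may depend on all the data.

Put $p:=s+1$, $k:=\lfloor p\rfloor$ and $K(x):=x/|x|^p$, so that $DK(x)=|x|^{-p}(I-p\,x\otimes x/|x|^2)$. Let $\lambda$ be a positive measure and
\[
H=\int DK(x-z)\,d\lambda(z),\qquad W_0=\int|x-z|^{-p}d\lambda(z)<\infty.
\]
Then $H=W_0I-pM$, where $M\geq0$ and $\tr M=W_0$. The $j$-th largest eigenvalue of $M$ is at most $W_0/j$. Hence, for $1\le j\le m$,
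\begin{equation}\label{eig}
H\geq(1-p/j)\,W_0\quad\mbox{on an $H$-invariant subspace of codimension $j-1$.}
\end{equation}

For $\mu\geq0$ and a point $x$ with $\int|x-z|^{-s}d\mu(z)<\infty$, set
\[
W(x,r):=\int\frac{d\mu(z)}{|x-z|^s(r+|x-z|)},\qquad T(x,r):=-r\,\partial_rW(x,r).
\]
When $T/W$ is small, the level set through $x$ is flat at scale $r$.

\begin{proposition}\label{pFlat}
For each such $x$ and each $r>0$ there is a $k$-dimensional subspace $L(x,r)$ with the following property. Let $x'$ be another such point, with $R^s\mu(x')=R^s\mu(x)$ and $|x'-x|\leq\Lambda r$, $\Lambda\geq1$. If
\[
\eta:=\frac{T(x,r)}{W(x,r)}+\frac{T(x',r)}{W(x',r)}\leq\frac1{6\Lambda},
\]
then $\dist(x'-x,L(x,r))\leq C\Lambda^2\eta\,r$.
\end{proposition}

\noindent{\it Proof.} We may assume $k<m$. Write $W,T$ and $W',T'$ for the values at $x$ and $x'$. With $u=|x-z|/r$ we have
\[
W=\int|x-z|^{-p}\frac u{1+u}\,d\mu(z),\qquad T=\int|x-z|^{-p}\frac u{(1+u)^2}\,d\mu(z).
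\]
Define $H$ and $W_0$ with $\lambda=\mu|_{\{u>1\}}$. Then $|W-W_0|\leq2T$, so $W_0\geq W/2$. Moreover,
\[
H(x'-x)=-\int\Big(K(x'-z)-K(x-z)-\chi_{\{u>1\}}DK(x-z)(x'-x)\Big)d\mu(z).
\]
We use Taylor's formula where $u>2\Lambda$, and bound the three terms separately where $u\leq2\Lambda$. This gives $|H(x'-x)|\leq C\Lambda^2r(T+T')$.

Splitting $W'$ at $|x'-z|=2\Lambda r$ gives $W'\leq CW+3\Lambda T'$. Thus $W'\leq CW$ and $T+T'\leq C\eta W$. Now let $L(x,r)$ be the orthogonal complement of the subspace in \eqref{eig} with $j=k+1>p$. \ep

We also need two classical identities. Let $X$ be a bounded random vector, $Z$ an independent standard Gaussian vector, and $Y=X+rZ$. Put $A:=r^{-2}{\rm Cov}(X\,|\,Y)$. The density $g$ of $Y$ satisfies $r^2\nabla^2\log g(Y)=A-I$. Let $h(r):=-\int g\log g$. De Bruijn's identity and the formula for the derivative of the Fisher information (see \cite{Vi}) then read
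\begin{equation}\label{ent}
r\,h'(r)=m-\EE\tr A,\qquad r\frac d{dr}\,\EE\tr A=2\,\EE\tr(A^2-A),
\end{equation}
and $0\leq\EE\tr A\leq m$.

Finally, let $\nu$ be a finite positive measure and $\Lambda\geq1$. Covering $B(x',\Lambda r)$ by balls of radius $r/2$, we get
\begin{equation}\label{cover}
\int_{B(x',\Lambda r)}\frac{d\nu(x)}{\nu(B(x,r))}\leq C\Lambda^m\qquad\mbox{for all }x'\in\RR^m,\ r>0.
\end{equation}

We turn to the estimate behind Theorem~\ref{tHalf}. On the exterior algebra of $\RR^m$ let $\gamma_j:=e_j\wedge\cdot+\iota_{e_j}$. These operators are symmetric and satisfy $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. Hence $\gamma(a):=\sum a_j\gamma_j$ is $|a|$ times an isometry, and $\DD:=\sum\gamma_j\partial_j$ satisfies $\DD^2=\Delta$. For a vector field $V$, the components of $\DD V$ are those of $\dv V$ and $\curl V$.

Let $V\in L^1(\RR^m,\RR^m)$ have compact support, and suppose that $\mu:=\DD V$ is a nonzero finite measure. For $\tau>0$ put
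\[
v:=e^{\tau\Delta}V,\qquad\omega:=e^{\tau\Delta}|\mu|,\qquad\sigma:=\frac{e^{\tau\Delta}\mu}\omega,\qquad N:=|v|+\sqrt\tau\,\omega .
\]
Thus $\DD v=\sigma\omega$ and $|\sigma|\leq1$.

\begin{proposition}\label{pMon}
There is $\eps_0=\eps_0(m)>0$ such that the following holds. Let $0<\eps\le\eps_0$, $P>0$, and
\[
\Phi(\ell):=\frac1{1+e^{P+\eps\ell}},\qquad I(\tau):=\int\omega\,\Phi\big(\log(\tau^{-1/4}N)\big)\,dx.
\]
Then for $0<\tau_0<1$,
\begin{equation}\label{mon}
I(\tau_0)\leq I(1)+C\eps\int_{\tau_0}^1\int\omega\,\big(1-|\sigma|^2+\sqrt\tau\,|\nabla\sigma|\big)\,dx\,\frac{d\tau}\tau.
\end{equation}
\end{proposition}

\noindent{\it Proof.} The function $v$ is real analytic in $x$ and does not vanish identically, so its zero set is null. All pointwise computations are made off this set. Put $e:=v/|v|$ and
\[
t:=\frac{\sqrt\tau\,\omega}N\in(0,1),\qquad b:=\sqrt\tau\,\frac{\nabla\omega}\omega,\qquad y:=\frac{\nabla|v|}\omega,\qquad q:=ty-(1-t)b,
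\]
\[
S:=\frac{|\nabla v|^2}{\omega^2}-|y|^2\ge0,\qquad\xi_j:=\langle\gamma_je,\sigma\rangle,\qquad\zeta:=\sqrt\tau\,\langle e,\DD\sigma\rangle .
\]
Then $|\xi|\leq1$ and $|\zeta|\leq C\sqrt\tau|\nabla\sigma|$. Since $\partial_\tau v=\Delta v=\DD(\sigma\omega)$, we have
\begin{gather*}
\sqrt\tau\,\nabla\log N=t(y+b)=b+q,\qquad\sqrt\tau\,\nabla t=-tq,\\
\tau\,\partial_\tau\log N=t\Big(\xi\cdot b+\zeta+\frac{\tau\Delta\omega}\omega+\frac12\Big),\\
\sqrt\tau\,\Delta|v|=\omega\Big(\xi\cdot b+\zeta+\frac{tS}{1-t}\Big),\qquad\dv(|v|\xi)=\omega\Big(|\sigma|^2+\frac{1-t}t\,\zeta\Big).
\end{gather*}

At a given point, choose orthonormal coordinates in which $y$ lies along the first axis. Then $\omega|y|\leq|\partial_1v|$, and so $\sum_{j\geq2}|\partial_jv|^2\leq\omega^2S$. Also $|\partial_1v|\leq|\DD v|+\sum_{j\geq2}|\partial_jv|$. This gives the Stein--Weiss type inequality
\begin{equation}\label{kato}
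|y|^2\leq2+2(m-1)S.
\end{equation}

Evaluate $\Phi$ and its derivatives at $\log(\tau^{-1/4}N)$, and set $w:=-\Phi'$ and $\kappa:=\Phi''/\Phi'$. Then $0<w\leq\eps$ and $|\kappa|\leq\eps$. Define the following polynomials in $t$, whose derivatives we denote by a dot:
\[
G:=\tfrac12(1-t)^2+\eps t(1-t),\qquad n:=\tfrac12(1-t)^2-t,\qquad f:=\tfrac14n^2+\tfrac12t^2-\tfrac1{16}.
\]
Note that $G(1)=0$, $f(0)=0$ and $\dot f=t-\frac12(2-t)n$. The formulas above give three identities:
\begin{align*}
\tau\partial_\tau(\omega\Phi)-\tau\dv\big((\Phi-tw)\nabla\omega\big)
&=\omega w\Big[|b|^2+(1-t)\,b\cdot q-t(\xi\cdot b+\zeta)\\
&\qquad\qquad-\tfrac t2+\tfrac14+\kappa t^2\,b\cdot(y+b)\Big],\\
\sqrt\tau\,\dv\big(wG\,\nabla|v|\big)
&=\omega w\Big[-\dot G\,t\,q\cdot y+G\Big(\xi\cdot b+\zeta+\frac{tS}{1-t}\Big)\\
&\qquad\qquad+\kappa Gt\,(y+b)\cdot y\Big],\\
\dv\big(wf\,|v|\xi\big)
&=\omega w\Big[f|\sigma|^2+\frac{1-t}t\,f\zeta-(1-t)\dot f\,\xi\cdot q\\
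&\qquad\qquad+\kappa f(1-t)\,\xi\cdot(y+b)\Big].
\end{align*}
Add them and use $t\,q\cdot y=|q|^2+(1-t)\,b\cdot q$. The right-hand side becomes $\omega w(Q+Q_1+Q_2)$, where
\begin{align*}
Q&:=|b|^2+(1-t)(2-t)\,b\cdot q+(1-t)|q|^2+n\,\xi\cdot b-(1-t)\dot f\,\xi\cdot q\\
&\qquad+f-\tfrac t2+\tfrac14+\tfrac12t(1-t)S,\\
Q_1&:=\eps\big[(2t-1)t\,q\cdot y+t(1-t)\,\xi\cdot b+t^2S\big]\\
&\qquad+\kappa\big[t^2b+Gt\,y+f(1-t)\xi\big]\cdot(y+b),\\
Q_2&:=\Big(G-t+\frac{1-t}t\,f\Big)\zeta-f\,(1-|\sigma|^2).
\end{align*}

The main term is a sum of nonnegative terms:
\begin{align}\label{sos}
Q={}&\Big|b+\tfrac12(1-t)(2-t)\,q+\tfrac12n\,\xi\Big|^2+t(1-t)\Big|q-\tfrac12\xi\Big|^2+\tfrac14t(1-t)^2(4-t)|q|^2\nonumber\\
&+\tfrac3{16}(1-2t)^2+\tfrac14\big(n^2+t(1-t)\big)(1-|\xi|^2)+\tfrac12t(1-t)S.
\end{align}
To check this, expand the squares and use $(2-t)^2+t(4-t)=4$ and the formula for $\dot f$.

It follows that $Q\geq c$. Indeed, for $t\notin[\frac14,\frac34]$ the fourth term suffices. For $t\in[\frac14,\frac34]$ the second and third terms control $|\xi|^2$, and the fifth controls $1-|\xi|^2$. The second term now gives $t(1-t)|q|^2\leq CQ$, and then the first gives $t|b|^2\leq CQ$. Using \eqref{kato} and the last term, we arrive at
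\[
Q\geq c\,\Sigma,\qquad\Sigma:=1+t|b|^2+t(1-t)|y|^2.
\]

In $Q_1$ we have $(2t-1)t\,q\cdot y=t^2|y|^2+O(\Sigma)$ and $|\kappa t^2\,b\cdot y|\leq\eps t^2|y|^2+\eps\Sigma$. The term $\eps t^2S$ is nonnegative. All other terms are $O(\eps\Sigma)$, because $|G|\leq C(1-t)$ and $|f|\leq Ct$. Hence $Q_1\geq-C\eps\Sigma$, and $Q+Q_1\geq0$ if $\eps_0$ is small. Finally, $|Q_2|\leq C(1-|\sigma|^2+\sqrt\tau|\nabla\sigma|)$ and $w\leq\eps$.

The three vector fields under the divergences are locally Lipschitz. For the second one, observe that $G/|v|$ is a polynomial in $t$ divided by $\sqrt\tau\,\omega$. They are bounded by multiples of $|\nabla\omega|$, $|\nabla v|$ and $|v|$, and so they have Gaussian decay. Integrate over $B(0,R)\times(\tau_0,1)$ with respect to $dx\,d\tau/\tau$ and let $R\to\infty$ to obtain \eqref{mon}. \ep

\section{The proofs of the main results}

\noindent{\it Proof of Theorem~\ref{tHalf}.} Multiply $V-a$ by a smooth cutoff function equal to $1$ on a ball. This does not change $\DD V$ or $F$ in the ball, and it only adds an integrable function to the cut-off measure. So we may assume that $a=0$ and that $V$ has compact support. Then, with $\mu=\DD V$,
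\[
V(x)=c_m\int\frac{\gamma(x-z)}{|x-z|^m}\,d\mu(z)\qquad\mbox{a.e.}
\]

Suppose that $|\mu|(B(x,r))\leq C_0r^{m-1+\beta}$ for all $r>0$, where $0<\beta<1$. Then this integral converges absolutely at $x$; call its value $V^*(x)$. Splitting it at $|z-x|=2r$, we find
\begin{equation}\label{mean}
r^{-m}\int_{B(x,r)}|V-V^*(x)|\leq C_\mu r^\beta,\qquad r>0.
\end{equation}
The same estimate holds for the Riesz transform of a finite signed measure. It shows that the principal value agrees with the limit of the means outside a set of dimension at most $m-1$. Since $R^{m-1}$ of a measure is curl free and its divergence is a multiple of the measure, the second assertion of the theorem follows from the first.

Assume that the first assertion fails. Then \eqref{frost} holds with $d'=m-1+\beta$ for some $\beta\in(\frac12,1)$. By \eqref{mean}, $V^*=0$ on $F_0$. Summing over dyadic annuli, we get $|v|\leq C_\mu\tau^{\beta/2}$ and $\omega\leq C_\mu\tau^{(\beta-1)/2}$ on the $\sqrt\tau$-neighborhood $U_\tau$ of $F_0$. Therefore
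\begin{equation}\label{low}
N\leq C_\mu\tau^{\beta/2}\ \mbox{ on }U_\tau,\qquad\int_{U_\tau}\omega\,dx\geq c\,|\mu|(F_0).
\end{equation}

Fix $P>0$. We apply Proposition~\ref{pMon} with
\[
\tau_0=e^{-L},\qquad\eps=\frac{2P}{(\beta/2-1/4)L},\qquad L\to\infty .
\]
By \eqref{low}, $\Phi\geq\frac12$ on $U_{\tau_0}$ for large $L$, so that $I(\tau_0)\geq\frac c2|\mu|(F_0)$. By dominated convergence, $I(1)\to\|\mu\|/(1+e^P)$.

The last term in \eqref{mon} tends to zero. Indeed, $\eps L$ is constant and
\[
\int\omega(1-|\sigma|^2)\,dx\leq2\big(\|\mu\|-\|e^{\tau\Delta}\mu\|_{L^1}\big)\longrightarrow0\qquad\mbox{as }\tau\to0.
\]
Moreover, $\frac d{d\tau}\int\omega|\sigma|^2=-2\int\omega|\nabla\sigma|^2$, whence $\int_0^1\!\int\omega|\nabla\sigma|^2\,dx\,d\tau\leq\|\mu\|$. By the Cauchy--Schwarz inequality, the term with $\nabla\sigma$ is at most $C\eps\sqrt L\,\|\mu\|$.

We conclude that $\frac c2|\mu|(F_0)\leq\|\mu\|/(1+e^P)$. For large $P$ this is a contradiction. \ep

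\noindent{\it Proof of Theorem~\ref{tAll}.} Suppose that the theorem fails for some $s$ and $m$. Then for a sequence $\delta\to0$, $\delta<1/10$, there are a measure $\mu\geq0$ and a compact set $F_0$ such that \eqref{frost} holds with $d'=p-\delta$ and $R^s\mu$ is constant on $F_0$. The integral defining $R^s\mu$ converges absolutely on $F_0$. We normalize $\mu(F_0)=1$ and put $\nu:=\mu|_{F_0}$.

Let $X$ have law $\nu$. Let $r$ be independent of $X$, with $\log_2(1/r)$ uniformly distributed on $(0,n)$. Here $n$ is an integer, chosen very large in terms of $\delta$, $\mu$ and $F_0$. Define $Y=X+rZ$ and $A$ as in \eqref{ent}. From now on expectations include the average over $r$, and all limits are taken as $\delta\to0$.

\medskip
\noindent{\it Step 1. Flatness at most scales.} For $x\in F_0$ and $\rho\leq1$ we have $c_\mu\leq W(x,\rho)\leq C_\mu\rho^{-\delta}$. Since $T/W=-r\partial_r\log W$, for large $n$
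\[
\EE\,\frac{T(X,r)}{W(X,r)}=\frac1{n\log2}\,\EE\log\frac{W(X,2^{-n})}{W(X,1)}\leq2\delta.
\]

Let $X'$ be a conditionally independent copy of $X$ given $(Y,r)$. Then $(X',r)$ has the same law as $(X,r)$. Also $|X'-X|\leq r(|Z|+|Z'|)$, where $Z'=(Y-X')/r$ is a standard Gaussian vector. By Proposition~\ref{pFlat}, $r^{-1}\dist(X'-X,L(X,r))$ tends to zero in probability, and hence in $L^2$.

Let $a_1\geq\dots\geq a_m\geq0$ be the eigenvalues of $A$, and put $\lambda:=\sum_{i>k}a_i$. This is the least trace of $A$ on a subspace of codimension $k$. Therefore
\begin{equation}\label{rank}
\EE\lambda\leq\EE\,r^{-2}\dist(X'-X,L(X,r))^2\longrightarrow0.
\end{equation}

\noindent{\it Step 2. Non-integer $s$.} By \eqref{frost}, the density of $X+\rho Z$ is at most $C_\mu\rho^{p-\delta-m}$ for $\rho\leq1$. Hence $h(\rho)\geq(m-p+\delta)\log\rho-C_\mu$. Averaging \eqref{ent} over $r$, we obtain for large $n$
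\[
\EE\tr A\geq p-2\delta,\qquad|\EE\tr(A^2-A)|\leq\delta.
\]
Since $\sum_{i\leq k}(a_i-1)^2\leq\tr(A^2-A)+k-\tr A+2\lambda$, it follows from \eqref{rank} that
\begin{equation}\label{proj}
\EE\sum_{i\leq k}(a_i-1)^2\leq k-p+o(1).
\end{equation}
If $s\notin\ZZ$, then $k<p$ and we have a contradiction.

From now on $p=k$ is an integer. By \eqref{rank} and \eqref{proj}, the distance from $A$ to the set of orthogonal projections of rank $p$ tends to zero in probability.

\medskip
\noindent{\it Step 3. The blow-ups are uniform.} Put $\nu_{X,r}:=\nu(X+r\,\cdot)/\nu(B(X,r))$. By \eqref{cover} and Fubini's theorem, for $\Lambda\geq1$,
\begin{equation}\label{tight}
\EE\,\frac{\nu(B(X,\Lambda r))}{\nu(B(X,r))}\leq C\Lambda^m,\qquad\EE\,\frac{\nu(B(X,r))}{\nu(B(X,r/\Lambda))}\leq C\Lambda^m.
\end{equation}
In particular, with probability at least $1-C/M$ we have $\nu_{X,r}(B(0,2^j))\leq M2^{j(m+1)}$ for all $j\geq0$. So the laws of $\nu_{X,r}$ are tight in the vague topology. Almost surely, any limit $\nu_\infty$ has polynomial growth and contains $0$ in its support.

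The matrix $A$ is the covariance of the probability measure proportional to $e^{-|z-Z|^2/2}d\nu_{X,r}(z)$. Under the above growth bound it depends continuously on $(\nu_{X,r},Z)$, and $Z$ is independent of $\nu_{X,r}$. Consequently, the Hessian of
\[
Z\mapsto\log\int e^{z\cdot Z-|z|^2/2}\,d\nu_\infty(z)
\]
is a projection of rank $p$ at every point. Its range is the linear span $\Pi$ of the support of $\nu_\infty$, so the Hessian is constant. By the uniqueness of the Laplace transform, $\nu_\infty=e^{l}H^p|_\Pi$ with $l$ affine. Polynomial growth forces $l$ to be constant. Hence $\nu_\infty=\sigma_\Pi$, the multiple of $H^p|_\Pi$ that gives mass one to the unit ball.

\medskip
\noindent{\it Step 4. Control of all other scales.} Let $\theta(x,\rho):=\rho^{-p}\nu(B(x,\rho))$. By Step~3, $\log_2(\theta(X,2r)/\theta(X,r))\to0$ in probability. This quantity is at least $-p$, and it has a bounded exponential moment by \eqref{tight}. So it tends to zero in $L^1$. Apply the Hardy--Littlewood maximal inequality along the progression $2^jr$. With probability tending to one,
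\begin{equation}\label{slow}
\Big|\log_2\frac{\theta(X,2^jr)}{\theta(X,r)}\Big|\leq\frac{|j|}4\qquad\mbox{whenever }2^{-n}\leq2^jr\leq2.
\end{equation}
In that case $\theta(X,r)\geq c_\mu r^{1/4}$.

By the Besicovitch differentiation theorem, there is $r_1>0$, independent of $n$, such that with probability at least $1-\delta$
\begin{equation}\label{dens}
\mu(B(X,\rho))\leq(1+\delta)\,\nu(B(X,\rho))\qquad\mbox{for all }\rho\leq r_1.
\end{equation}

We now condition on the event $2^{-n/2}\leq r\leq2^{-n/4}$, which has probability $1/4$. Call $x\in F_0$ {\it good} if
\[
\mu(B(x,\rho))\leq C\,\theta(x,r)\,\rho^p\max(\rho/r,r/\rho)^{1/2}\qquad\mbox{for all }\rho>0.
\]
If \eqref{slow} and \eqref{dens} hold and $n$ is large, then $X$ is good. There are three ranges to check.
\begin{itemize}
\item For $2^{-n}\leq\rho\leq r_1$, use \eqref{slow} and \eqref{dens}.
\item For $\rho>r_1$, use $\|\mu\|<\infty$ and $\theta(X,r)r^{-1/2}\geq c_\mu2^{n/16}$.
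\item For $\rho<2^{-n}$, use \eqref{frost}, $\theta(X,r)r^{1/2}\geq c_\mu2^{-3n/8}$ and $\rho^{1/2-\delta}\leq2^{-2n/5}$.
\end{itemize}
Thus $X$ is good with probability tending to one. By \eqref{cover}, the $\nu$-proportion of points of $B(X,r)$ that are not good also tends to zero in mean.

For each $\delta$ choose a realization of $(X,r)$ with all these properties, and put $\mu_\delta:=\mu(X+r\,\cdot)/\nu(B(X,r))$. Along a subsequence, $\mu_\delta\to\sigma_\Pi$ vaguely for some $p$-dimensional subspace $\Pi$. The rescaled good points that are close to $\Pi$ form sets $E_\delta\subset B(0,1)$ with the following properties:
\begin{itemize}
\item $0\in E_\delta$, $\mu_\delta(B(0,1)\setminus E_\delta)\to0$ and $\sup_{x\in E_\delta}\dist(x,\Pi)\to0$;
\item $R^s\mu_\delta$ is constant on $E_\delta$;
\item $\mu_\delta(B(x,\rho))\leq C\rho^p\max(\rho,1/\rho)^{1/2}$ for all $x\in E_\delta$ and $\rho>0$.
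\end{itemize}

\noindent{\it Step 5. Integer $s$.} Fix $\Lambda>4$ and a smooth radial function $\chi$ with $0\le\chi\le1$, equal to $1$ on $B(0,\Lambda)$ and to $0$ outside $B(0,2\Lambda)$. For $x\in E_\delta$ we split
\[
0=\int\big(K(x-z)-K(-z)\big)\,d\mu_\delta(z)
\]
by means of $\chi$ and $1-\chi$. By Taylor's formula and the growth bound, the part with $1-\chi$ equals $H_\delta x+O(\Lambda^{-1/2})$, where
\[
H_\delta:=\int DK(-z)(1-\chi(z))\,d\mu_\delta(z).
\]

In the part with $\chi$, the balls of radius $\rho<1$ about the two singularities contribute $O(\rho^{1/2})$. So, uniformly in $x\in E_\delta$, this part differs by $o(1)$ from the same integral with respect to $\sigma_\Pi$. That integral is a continuous function of $x$. On $\Pi$ the kernel $K$ is the Newtonian field of $\RR^p$, so by Newton's theorem the integral equals $x$ for $x\in\Pi\cap B(0,1)$. Hence
\[
|(H_\delta+I)x|\leq C\Lambda^{-1/2}+o(1),\qquad x\in E_\delta,
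\]
with $C$ independent of $\Lambda$.

By \eqref{eig} with $j=p$, we have $H_\delta+I\geq I$ on an invariant subspace of codimension $p-1$. Therefore $E_\delta$ lies within distance $C\Lambda^{-1/2}+o(1)$ of a subspace of dimension $p-1$. Passing to the limit, we find that $\Pi\cap B(0,1)$ lies within distance $C\Lambda^{-1/2}$ of such a subspace. Since $\dim\Pi=p$, this is impossible for large $\Lambda$. \ep

\end{document}
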